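\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ht}{\widetilde{H}}

\begin{document}

\title[Connectivity of the random neighborhood complex]{The connectivity of the neighborhood complex of a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The faces of the neighborhood complex $\N[G]$ are the sets of vertices of $G$ that share a neighbor. Lov\'asz showed that its connectivity bounds the chromatic number of $G$ from below.

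We prove that $\N[G(n,1/2)]$ almost always has connectivity $(2+o(1))\log_2 n$, asymptotic to the clique number, and that all of its homology lies in dimensions $(2+o(1))\log_2 n$. This closes a gap of a factor of four and corrects a published upper bound on the connectivity. For $p=n^\alpha$ we find the exact interval of exponents on which each homology group is nontrivial, up to its endpoints. The method also proves Kahle's bouquet-of-spheres conjecture for random clique complexes.
\end{abstract}

\maketitle

\section{Introduction}

Topology entered graph coloring in 1978, with Lov\'asz's solution of the Kneser conjecture \cite{Lovasz}. To a finite simple graph $G$ he attached the {\it neighborhood complex} $\N[G]$, in which a set of vertices is a face when some vertex is adjacent to all of them. Recall that a nonempty space is {\it $k$-connected} if $\pi_0,\dots,\pi_k$ are trivial. The largest such $k$ is its {\it connectivity}.

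\begin{theorem}[Lov\'asz]\label{lovasz}
A graph whose neighborhood complex is $k$-connected has chromatic number at least $k+3$.
\end{theorem}

Kahle \cite{Kahle} asked what this gives for the random graph $G(n,p)$, which has $n$ vertices and independent edges of probability $p$. A statement holds {\it almost always (a.a.)} if its probability tends to $1$ as $n\to\infty$. Kahle showed that a.a.\ $\N[G(n,1/2)]$ has connectivity at least $(1-\epsilon)\log_2 n$ and no homology above dimension $(4+\epsilon)\log_2 n$. For $p=n^\alpha$ he showed that $\Ht_k$ vanishes when $\alpha>-1/(k+2)$, and also when $\alpha$ is below roughly $-4/(k+2)$. Shukla and Yogeshwaran \cite{SY} sharpened the first of these thresholds for real coefficients, without changing its exponent, and asked for sharp bounds.

Our goal is to locate the homology. It sits at the clique number, which for $p=1/2$ is twice the known lower bound and half the known upper bound. This contradicts nonvanishing statements in \cite{Kahle} and \cite{SY}, including the upper bound $(4/3+\epsilon)\log_2 n$ on the connectivity. Those statements rest on \cite[Theorem 2.7]{Kahle}, and Example~\ref{counter} is an eleven-vertex counterexample to that theorem. The vanishing theorems of both papers are unaffected.

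\section{Statement of results}

Throughout, $p\in(0,1)$ and the integer $k\ge0$ may depend on $n$. Logarithms are natural unless a base is shown. Homology is reduced, with integer coefficients unless we say otherwise.

\begin{theorem}\label{lower}
There is an absolute constant $C$ such that if
\[
n^2p^{k+2}\ \ge\ C\log^2 n\cdot\min\Big\{5^k,\ \Big(\frac{k+3}{p}\Big)^{8\log(k+3)}\Big\},
\]
then a.a.\ $\Ht_i(\N[G(n,p)])=0$ for all $i\le k$.
\end{theorem}

\begin{theorem}\label{upper}
Let $k\le\log^2n$ and $g=\min\{25(k+2),(\log n)^{2/3}\}$. If
\[
n^2p^{k+1}\le(\log n)^{-g},
\]
then a.a.\ $\Ht_i(\N[G(n,p)];\mathbb A)=0$ for all $i\ge k$ and all abelian groups $\mathbb A$.
\end{theorem}

A neighborhood complex is never acyclic, so each theorem shows that the other is nearly sharp. We spell this out first for dense graphs, including $p=1/2$.

\begin{corollary}\label{dense}
Fix $\epsilon\in(0,1)$. Suppose that $p=n^{-o(1)}$ and $p\le1-\epsilon$, and put $\ell=2\log_{1/p}n$. Then a.a.\ $\N[G(n,p)]$ is $\lfloor(1-\epsilon)\ell\rfloor$-connected, has no homology in dimensions at least $(1+\epsilon)\ell$, and has nontrivial homology in between. If $p$ is fixed, the two bounds can be replaced by
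\[
\ell-O\big((\log\log n)^2\big)\qquad\text{and}\qquad \ell+O\big((\log n)^{2/3}\log\log n\big).
\]
\end{corollary}

For sparse graphs a single dimension survives.

\begin{corollary}\label{sparse}
Fix $k\ge1$ and $\alpha<0$, and let $p=n^\alpha$. If
\[
\frac{-2}{k+1}<\alpha<\frac{-2}{k+2},
\]
then a.a.\ $\Ht_k(\N[G(n,p)])$ is free and nonzero, and all other homology groups vanish. If moreover $k\ge3$, the complex is a.a.\ homotopy equivalent to a bouquet of $k$-spheres. If $\alpha$ lies outside the closure of this interval, then a.a.\ $\Ht_k(\N[G(n,p)])=0$.
\end{corollary}

The proof of Theorem~\ref{lower} also applies to the {\it clique complex} $X(G)$, whose faces are the cliques of $G$. We discuss the consequences in Section~\ref{cliques}.

\begin{theorem}\label{flag}
There is an absolute constant $C$ such that if $np^{k+1}\ge C\,5^k\log n$, then a.a.\ $\Ht_i(X(G(n,p)))=0$ for all $i\le k$.
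\end{theorem}

\section{Proofs}

Complexes are finite and contain the empty face. It is convenient to grade chains by their number of vertices, so we write $h_s(X)=\Ht_{s-1}(X)$ and call $s$ the {\it degree}. Thus $h_s=0$ for $s<0$, and $h_0(X)\neq0$ only if $X=\{\emptyset\}$. For a set of vertices $T$, let $X[T]$ be the induced subcomplex. For a face $\tau$ {\it outside} $T$, meaning disjoint from it, put
\[
X_\tau[T]=\{\sigma\subseteq T:\sigma\cup\tau\in X\}.
\]
The first two lemmas hold with any coefficients.

\begin{lemma}\label{push}
If $h_{s-|\tau|}(X_\tau[T])=0$ for every nonempty face $\tau$ outside $T$, then $h_s(X[T])\to h_s(X)$ is onto. If the same holds for $\tau=\emptyset$, then $h_s(X)=0$.
\end{lemma}

\begin{proof}
Write a cycle as $z=\sum_\tau\tau*z_\tau$, where $z_\tau$ is a chain of $X_\tau[T]$. If $\tau$ has maximum size subject to $z_\tau\ne0$, then $z_\tau$ is a cycle. If $\tau\neq\emptyset$, then $z_\tau=\partial w$ for a chain $w$ of $X_\tau[T]$. Adding $\pm\partial(\tau*w)$ to $z$ removes the term of $\tau$ and changes only the terms of proper subsets of $\tau$. Repeat.
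\end{proof}

We now replace the neighborhood complex by a complex with simpler links. For a graph on $V$, let $\Gamma(A)$ be the set of common neighbors of $A$, with $\Gamma(\emptyset)=V$. For $U,W\subseteq V$, let $\B(U,W)$ be the complex on the disjoint union $U\sqcup W$ whose faces are the pairs $(A,B)$ with $A\subseteq U$ and $B\subseteq W\cap\Gamma(A)$. Its links and induced subcomplexes have the same form. The complex $\B(V,V)$ is the box complex $\mathsf B_0(G)$ of \cite{MZ}, and part (ii) below is the homological form of a theorem of Csorba \cite{Csorba}.

\begin{lemma}\label{box}
{\rm(i)} If $\Gamma(A)$ meets $W$ for every $s$-subset $A$ of $U$, then $h_s(\B(U,W))=0$. In particular, $h_s(\B(U,W))\ne0$ forces $|U|,|W|\ge s$.

{\rm(ii)} $h_{k+2}(\B(V,V))\cong\Ht_k(\N[G])$.
\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{push} with $T=W$. The complex $X_A[T]$ is the full simplex on $W\cap\Gamma(A)$. For (ii), the same argument shows that the faces $(A,B)$ with $\Gamma(A)\neq\emptyset$ form an acyclic subcomplex. Its union with the simplex on the first copy of $V$ is $\B(V,V)$, and their intersection is $\N[G]$. Apply Mayer--Vietoris.
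\end{proof}

To prove Theorem~\ref{lower}, we reserve some vertices and show that each of them kills a definite {\it fraction} of the remaining homology. Sprinkling, together with Hadamard's bound on torsion, was used for integer homology by Hoffman, Kahle and Paquette \cite{HKP}. Mehta \cite{Mehta} combined it with the surjectivity in Lemma~\ref{push} to study clique complexes. The new ingredient here is a choice of generators adapted to the neighborhood of the vertex being added.

\begin{definition}
Let $b\ge0$ be real. A set of vertices $T$ is an {\it $(s,b)$-core} of $X$ if
\begin{itemize}
\item[(a)] $h_{s-1-|\tau|}(X_\tau[T])=0$ for every face $\tau$ outside $T$, including $\emptyset$, and
\item[(b)] $h_{s-|\tau|}(X_\tau[T])=0$ for every face $\tau$ outside $T$ with $|\tau|>b$.
\end{itemize}
\end{definition}

A core of $X$ is also a core of every induced subcomplex containing it.

\begin{lemma}\label{generate}
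If $T$ is an $(s,b)$-core of $X$, then $h_s(X)$ is generated by the images of the groups $h_s(X[T\cup\tau])$, where $\tau$ is a face outside $T$ with $|\tau|\le b$.
\end{lemma}

\begin{proof}
Follow the proof of Lemma~\ref{push}. If $|\tau|>b$, remove the term of $\tau$ as before. If $0<|\tau|\le b$, then $\partial(\tau*z_\tau)$ is a cycle in $Y=\bigcup_{\tau'\subsetneq\tau}X[T\cup\tau']$. By (a) and Lemma~\ref{push}, $h_{s-1}(Y)=0$. Hence $\partial(\tau*z_\tau)=\partial w$ for a chain $w$ of $Y$. Now $\tau*z_\tau-w$ is a cycle of $X[T\cup\tau]$. Subtracting it removes the term of $\tau$ and changes only the terms of proper subsets. We end with a cycle of $X[T]$.
\end{proof}

A {\it $t$-random} subset contains each element independently with probability $t$. We next show that if random subsets tend to be cores, then a few random subsets carry all the homology.

\begin{lemma}\label{sprinkle}
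Let $s\ge1$, and let $X$ be a complex with $N$ vertices, partitioned as $U\sqcup W$. Fix $\theta\in(0,1)$, numbers $1=t_0\ge t_1\ge\dots\ge t_d=p$, and $b_1,\dots,b_d\ge0$. Let $\rho_j$ be the probability that $U\cup T$ is not an $(s,b_j)$-core, where $T$ is a $\theta t_j$-random subset of $W$. Put
\[
c_j=\big((1-\theta)t_j/t_{j-1}\big)^{b_j},\qquad c=c_1\cdots c_d .
\]
If $S_1,\dots,S_{2m}$ are independent $p$-random subsets of $W$, then the images of the groups $h_s(X[U\cup S_i])$ generate $h_s(X)$, except with probability at most
\[
2m(\rho_1+\dots+\rho_d)+(s+1)(N+m)^se^{-cm}.
\]
\end{lemma}

\begin{proof}
Produce a $p$-random set $S$ by the following {\it trial}. Put $R_0=W$, let $R_j$ be a $(t_j/t_{j-1})$-random subset of $R_{j-1}$, and put $S=R_d$. Also let $T_j$ be a $\theta$-random subset of $R_j$. The trial {\it fails at stage $j$} if $U\cup T_j$ is not an $(s,b_j)$-core of $X$. This has probability $\rho_j$.

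Fix a quotient $Q$ of $h_s(X)$, and write $Q(R)$ for the image of $h_s(X[U\cup R])$ in $Q$. Let $\mu$ denote either rank or, if $Q$ is finite, $\log_2$ of the order. Both are nonnegative and additive in short exact sequences. We claim that
\begin{equation}\label{decay}
\E\big[\mu(Q/Q(S))\,\mathbf 1_{\text{no failure}}\big]\le(1-c)\,\mu(Q).
\end{equation}
Put $\xi_j=\mu(Q)$ if the trial fails by stage $j$, and $\xi_j=\mu(Q(R_j))$ otherwise. The left side of \eqref{decay} is $\mu(Q)-\E\xi_d$, and $\xi_0=\mu(Q)$. So it suffices to show that $\E\xi_j\ge c_j\E\xi_{j-1}$.

Condition on $R_0,\dots,R_{j-1}$ and $T_1,\dots,T_j$. If there has been a failure, then $\xi_j\ge\xi_{j-1}$. Otherwise list the faces $\tau_1,\tau_2,\dots$ of size at most $b_j$ in $R_{j-1}\setminus T_j$. By Lemma~\ref{generate}, the groups $Q_i=Q(T_j\cup\tau_i)$ generate $Q(R_{j-1})$. So the numbers
\[
\delta_i=\mu\big(Q_i/(Q_i\cap(Q_1+\dots+Q_{i-1}))\big)
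\]
sum to $\xi_{j-1}$. Omitting some of $Q_1,\dots,Q_{i-1}$ can only increase $\delta_i$, and therefore $\xi_j\ge\sum_{\tau_i\subseteq R_j}\delta_i$. Under our conditioning, the vertices of $R_{j-1}\setminus T_j$ lie in $R_j$ independently, each with probability at least $(1-\theta)t_j/t_{j-1}$. Thus $\tau_i\subseteq R_j$ with probability at least $c_j$, and \eqref{decay} follows.

Apply \eqref{decay} to the first $m$ trials in turn, with $\mu$ the rank, dividing out the image each time. The initial rank is at most $N^s$. So the probability that no trial fails and the remaining quotient $Q$ is infinite is at most $N^se^{-cm}$.

Suppose that $Q$ is finite. Form $X'$ by attaching to $X$ a cone over $X[U\cup S_i]$ for each $i\le m$. By the exact sequence of $(X',X)$, the group $Q$ embeds in the torsion of $h_s(X')$. This is the torsion of the cokernel of a boundary matrix with at most $(N+m)^s$ rows, whose columns have length $\sqrt{s+1}$. Its order divides every nonzero minor of largest size, so Hadamard's inequality gives $\log_2|Q|\le s(N+m)^s$. Now apply \eqref{decay} to the other $m$ trials with $\mu=\log_2|\cdot|$. The probability that none fails and a nonzero quotient remains is at most $s(N+m)^se^{-cm}$.
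\end{proof}

We use this lemma in an induction on the degree. Take disjoint sets $U,W$ whose sizes are independent Poisson variables with means $x,y$, and join each pair in $U\times W$ independently with probability $p$. Let $\Po(x,y)$ be the resulting complex $\B(U,W)$.

\begin{proposition}\label{poisson}
Let $n\ge10$ and $r\ge3$ be integers, and let $L\ge1$. Let $(K_s)$ be either of the sequences
\[
{\rm(I)}\ \ K_s=4^{s+2}L^2,\qquad
{\rm(II)}\ \ K_s=(8Lr^2/p)^2(s+1)^\kappa,\ \text{ where }\kappa=2\log(r/p).
\]
For $0<x,y\le n$ and $0\le s<r$, call $(x,y,s)$ \emph{admissible} if $xyp^s\ge K_s$ or $\max(x,y)p^s\ge L$. For every admissible triple,
\[
\Pr[h_s(\Po(x,y))\neq0]\le n^{4s}e^{-L}.
\]
\end{proposition}

\begin{proof}
If $yp^s\ge L$, the expected number of $s$-subsets of $U$ with no common neighbor in $W$ is at most $n^se^{-L}$, and Lemma~\ref{box}(i) applies. The case $xp^s\ge L$ is symmetric. This covers $s=0$, since $K_0\ge L^2$. So assume that $s\ge1$, that the result holds in lower degrees, and that
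\[
x\ge y,\qquad xp^s<L,\qquad xyp^s\ge K_s.
\]
Put $\theta=(K_{s-1}/K_s)^{1/2}$ and $\nu=(1-\theta)x$. We first choose parameters for Lemma~\ref{sprinkle}, with $d\le2$, so that
\begin{gather}
c\nu\ge8L,\label{rate}\\
(\theta xp^i,\ \theta t_jy,\ s-i)\ \text{ is admissible whenever } b_j<i\le s.\label{adm}
\end{gather}

In case (I), $\theta=1/2$ and $y>K_s/L\ge2L$. Let $a$ be the largest integer with $yp^a\ge2L$, so that $0\le a<s$. Take
\[
d=2,\qquad t_1=\frac{2L}{yp^a}\in(p,1],\qquad b_1=s-a-1,\qquad b_2=s-a.
\]
If $i>b_j$, then $\theta t_jyp^{s-i}\ge L$, which gives \eqref{adm}. Also $c=4^{a-s}yp^s/L$, so $c\nu\ge4^{-s}K_s/(2L)=8L$.

In case (II), take $d=1$ and $b_1=1+s\log(1/p)/\kappa$. For $b_1<i\le s$ we have
\[
K_{s-i}/K_{s-1}=\big(1-(i-1)/s\big)^\kappa\le p.
\]
Hence $\theta^2xyp^{s+1}\ge pK_{s-1}\ge K_{s-i}$, which gives \eqref{adm}. Since $\kappa\ge2$, we have $1-\theta\ge1/(s+1)\ge1/r$. Thus $c\ge(p/r)^{b_1}=p^{1+s/2}/r$ and $\nu\ge\sqrt{xy}/r\ge8Lrp^{-1-s/2}$, which gives \eqref{rate}.

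Now split $U$ into independent Poisson parts $U_0,U_1$ with means $\theta x$ and $\nu$. Put $X=\B(U_0,W)$. We show that the map $\iota:h_s(X)\to h_s(\B(U,W))$ is likely to be both onto and zero.

For an $i$-subset $A$ of $U_1$ with $1\le i\le s$, the complex $\B(U_0,W\cap\Gamma(A))$ is distributed as $\Po(\theta x,yp^i)$. The triple $(\theta x,yp^i,s-i)$ is admissible, because $\theta K_s\ge K_{s-1}\ge K_{s-i}$. By Lemma~\ref{push} and induction, $\iota$ is onto except with probability at most
\[
\sum_{i\ge1}n^in^{4(s-i)}e^{-L}\le2n^{4s-3}e^{-L}.
\]

Next let $T$ be a $\theta t_j$-random subset of $W$, so that $|T|$ and $|W\setminus T|$ are independent Poisson variables. For an $i$-subset $B$ of $W\setminus T$, the complex $X_B[U_0\cup T]$ is distributed as $\Po(\theta xp^i,\theta t_jy)$. For $i<s$ these parameters are admissible in degree $s-1-i$, because $\theta^2xyt_jp^{s-1}\ge K_{s-1}$. For $b_j<i\le s$ they are admissible in degree $s-i$, by \eqref{adm}. Averaging over $X$, we get
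\[
\E\rho_j\le\Big(\sum_{i\ge0}n^in^{4(s-1-i)}+\sum_{i\ge1}n^in^{4(s-i)}\Big)e^{-L}\le2n^{4s-3}e^{-L}.
\]

Put $m=\lfloor\nu/4\rfloor$. By \eqref{rate}, $n\ge\nu\ge8L$ and $cm\ge L$. By Chernoff's bounds, $|U_1|\ge2m$ and $X$ has at most $4n$ vertices, except with probability at most $2e^{-L}$. Given $X$, the neighborhoods $S$ of the vertices of $U_1$ are independent $p$-random subsets of $W$, and each $X[U_0\cup S]$ is coned off in $\B(U,W)$. So Lemma~\ref{sprinkle} bounds the probability that $\iota\neq0$. Altogether, $h_s(\B(U,W))\ne0$ with probability at most
\[
\big(2n^{4s-3}+2+4n^{4s-2}+(s+1)(5n)^s\big)e^{-L}\le n^{4s}e^{-L}.\qedhere
\]
\end{proof}

Now we pass from random bipartite graphs to $G(n,p)$.

\begin{proof}[Proof of Theorem \ref{lower}]
Put $r=k+3$ and $L=5r\log n$. For large $C$, the hypothesis gives $n^2p^{k+2}\ge9K_{k+2}$ for one of the two sequences in Proposition~\ref{poisson}. It also forces $k=o(n)$.

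Split the vertex set $V$ into parts $U,W$ whose sizes differ by at most one. Let $X=\B(V,V)$, and let $T$ consist of the first copy of $U$ and the second copy of $W$. A face outside $T$ is a pair $\tau=(A,B)$ with $A\subseteq W$ and $B\subseteq U$, and
\[
X_\tau[T]=\B(U\cap\Gamma(B),\,W\cap\Gamma(A)).
\]
Fix any such sets $A,B$ with $i=|A|+|B|\le s\le k+2$. The two sides of the complex on the right are determined by the edges inside $U$ and inside $W$ respectively. They are $p^{|B|}$-random and $p^{|A|}$-random subsets of sets of sizes $u,w\ge n/3$, independent of each other and of the edges between $U$ and $W$.

Replacing $u,w$ by independent Poisson variables with these means gives the complex $\Po(up^{|B|},wp^{|A|})$, whose parameters are admissible in degree $s-i$. The two variables equal their means with probability at least $1/(e^2\sqrt{uw})\ge1/(8n)$. So our complex has $h_{s-i}\ne0$ with probability at most $8n\cdot n^{4(s-i)}e^{-L}$. There are at most $n^i$ pairs $(A,B)$ of size $i$. Summing over these and over $i\le s\le k+2$ gives at most $8r^2n^{4k+9-5r}=o(1)$. Lemmas~\ref{push} and~\ref{box}(ii) finish the proof.
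\end{proof}

The clique complex needs only a simpler version of this induction.

\begin{proof}[Proof of Theorem \ref{flag}]
Let $\mathcal X(y)$ be the clique complex of a random graph with edge probability $p$ and a Poisson number of vertices of mean $y\le n$. We claim, for $n\ge10$ and $L\ge1$, that
\[
yp^s\ge4^{s+2}L\quad\text{implies}\quad\Pr[h_s(\mathcal X(y))\ne0]\le n^{4s}e^{-L}.
\]
For $s=0$ the probability is $e^{-y}$. For $s\ge1$, split the vertices into independent Poisson parts $W,U_1$, each of mean $\nu=y/2$. Let $X$ be the complex induced on $W$. The link in $W$ of an $i$-subset of $U_1$, with $i\ge1$, is distributed as $\mathcal X(yp^i/2)$. Induction applies to it in degree $s-i$.

Use Lemma~\ref{sprinkle} with $U=\emptyset$, $\theta=1/2$, $d=1$ and $b_1=s$. Condition (b) for a core is then automatic. Condition (a) concerns complexes distributed as $\mathcal X(yp^{i+1}/4)$ in degree $s-1-i$, and induction applies to these too. Finally, $c\nu=(p/2)^sy/2\ge8L$. The estimates in the last three paragraphs of the proof of Proposition~\ref{poisson} therefore hold unchanged, and prove the claim.

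Take $y=n$ and $L=5(k+2)\log n$, and sum over $s\le k+1$. Conditioning on having exactly $n$ vertices costs a factor of at most $e\sqrt n$, so the total probability is $o(1)$.
\end{proof}

Next we prove that homology vanishes above the clique number. For clique complexes in a fixed dimension, Kahle \cite{Clique} showed that a minimal cycle has few vertices and large minimum degree, and so cannot occur; see also \cite{Malen}. Here we first reduce to faces with balanced sides, and we confine each piece of a cycle only approximately. Step~2 uses a maximum-degree procedure in the spirit of Kleitman and Winston \cite{KW}.

\begin{proof}[Proof of Theorem \ref{upper}]
Let $n$ be large. Put $s=k+2$ and $\lambda=g\log\log n\le\log n$, so that $n^2p^{s-1}\le e^{-\lambda}$. Define
\[
q=\Big\lfloor\frac{(s-1)\lambda}{12\log n}\Big\rfloor,\qquad M=\frac{17s\log n}{\lambda},\qquad D=\frac{2M}{q+1}.
\]
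Then
\[
np^{(s-1-2q)/2}\le e^{-\lambda/2}(n^2e^\lambda)^{q/(s-1)}\le e^{-\lambda/4}.
\]
Also $M+1\le\log^3n$ and $D\le816\lambda^{-2}\log^2n$. Either $g=25s$, or else $g=(\log n)^{2/3}$ and $D=o(g)$. In both cases $\min(s,D)\le g/25$, and hence
\begin{equation}\label{cost}
3(M+1)^{\min(s,D)}\;np^{(s-1-2q)/2}\le e^{-\lambda/8}.
\end{equation}

Put $a=\lceil s/2\rceil$ and $b=\lfloor s/2\rfloor$, and note that $a\ge b>q$. Call a face $(A,B)$ of $\B(V,V)$ {\it balanced} if $|A|=a$ and $|B|=b$. It is a copy of $K_{a,b}$ on $s$ distinct vertices of the graph. Call two balanced faces {\it adjacent} if they share a face with sides of sizes $a-1$ and $b-1$. {\it Components} refer to this adjacency.

\smallskip
{\it Step 1. A.a.\ for each component there is a set $Z\subseteq V$, with $|Z|\le M$, such that every face of the component has at most $q$ vertices outside $Z$.}

Start with $Z$ the vertex set of one face $\sigma_0$. Suppose that some face of the component has more than $q$ vertices outside $Z$. Follow a path to it from $\sigma_0$, and take the first face on the path with this property. It has $v\in\{q+1,q+2\}$ vertices outside $Z$. Add them to $Z$, and repeat as long as $|Z|\le M$.

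Suppose that the chosen face has $v'$ new vertices on one side and $v''\ge v'$ on the other. The number of its edges meeting a new vertex is at least
\[
v's+(v''-v')\frac{s-1}2-v'v''=\frac{v(s-1)}2-v'(v''-1)\ge\frac{v(s-1-q)}2.
\]
None of these edges was counted earlier. Given $Z$, there are at most $(M+1)^sn^v$ choices for the face, and $s\le v\min(s,D)$. By \eqref{cost}, this step contributes a factor of at most $(e^{-\lambda/8}/3)^v$ to the expected number of such sequences of faces. An integer $w$ has at most $2^w$ compositions. So the expected number of sequences that make $|Z|$ exceed $M$ is at most
\[
n^s\sum_{w>M-s}2^w(e^{-\lambda/8}/3)^w\le3n^se^{-\lambda(M-s)/8}\le3n^{-s}.
\]

\smallskip
{\it Step 2. A.a.\ $h_{s'}(\B(U,W);\mathbb A)=0$ for all $\mathbb A$, all $s'\ge s-q$, and all $U,W\subseteq V$ with $|U\cup W|\le M$.}

Given a counterexample, pass to a minimal induced subcomplex with $h_{s'}\ne0$. By Lemma~\ref{push}, each of its vertex links has $h_{s'-1}\neq0$. If some vertex has at least $D$ non-neighbors on the opposite side, pass to its link, lower $s'$ by one, and start again. Each such move discards more than $D$ of at most $2M$ vertices, so there are at most $q$ moves.

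We reach nonempty sets $U,W$ and a degree $s'\ge s-2q$. Every vertex now has fewer than $D$ non-neighbors on the opposite side. By Lemma~\ref{box}(i) applied to its link, it has at least $s-1-2q$ neighbors there. So the edges joining $U$ to $W$ form a graph of minimum degree at least $s-1-2q$ on $v=|U\cup W|\le M$ vertices.

This graph is determined by $U$, $W$ and the non-neighbors in $W$ of each vertex of $U$. That leaves at most $(3n(M+1)^D)^v$ possibilities. If $s<D$, we instead keep only $s-1-2q$ chosen edges at each vertex, which leaves at most $(n(M+1)^s)^v$ possibilities. Each possibility has at least $v(s-1-2q)/2$ edges. By \eqref{cost}, the probability that one occurs is at most $\sum_{v\ge1}e^{-\lambda v/8}=o(1)$.

\smallskip
{\it Step 3. The conclusions of Steps 1 and 2 imply that $h_s(X;\mathbb A)=0$ for every $X=\B(U,W)$ with $U,W\subseteq V$.}

Grade the chains of $X$ by $(|A|,|B|)$. Then $\partial=\partial_1+\partial_2$, where $\partial_1$ and $\partial_2$ are anticommuting differentials that delete a vertex of $A$ and of $B$ respectively. Call a subcomplex $Y$ {\it exact} if, on its chains, $\partial_1$ is exact in the bidegrees $(i,j)$ with $i\ge a$, and $\partial_2$ is exact in those with $j\ge b$. The usual staircase argument gives two facts about an exact subcomplex.

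First, a cycle $z$ of degree $s$ with $z_{a,b}=0$ is a boundary. Indeed, let $i>a$ be least with $z_{i,s-i}\neq0$. Then $\partial_1z_{i,s-i}=0$, so $z_{i,s-i}=\partial_1w$. Subtracting $\partial w$ removes this term and changes only the next one. Repeat, and treat the terms with $i<a$ symmetrically.

Second, any chain $\gamma$ of bidegree $(a,b)$ with $\partial_1\partial_2\gamma=0$ is the $(a,b)$-term of a cycle. Start from $z_{a,b}=\gamma$. Given $z_{i,j}$ with $i\ge a$ and $\partial_1\partial_2z_{i,j}=0$, solve $\partial_1z_{i+1,j-1}=-\partial_2z_{i,j}$. Then $\partial_1\partial_2z_{i+1,j-1}=0$, so we can continue. Do the same in the other direction.

The complex $X$ is exact, because fixing one side of a face leaves a full simplex on the other. Let $z$ be a cycle of $X$ of degree $s$. Then $\partial_1\partial_2z_{a,b}=0$. Split $z_{a,b}$ into pieces $\gamma$ according to components. Their images under $\partial_1\partial_2$ have disjoint supports, so $\partial_1\partial_2\gamma=0$ for each piece.

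Fix a piece $\gamma$, and take $Z$ from Step 1. Let $T$ be the set of vertices of $X$ that are copies of elements of $Z$. Let $Y$ consist of the faces of $X$ with at most $q$ vertices outside $T$. Then $\gamma$ is a chain of $Y$, and $h_s(Y;\mathbb A)=0$ by Step 2 and Lemma~\ref{push}.

The subcomplex $Y$ is also exact. For if $(A,B)\in Y$ and $|A|\ge a>q$, then $A$ contains a vertex of $T$, and $\{A':(A',B)\in Y\}$ is a cone on that vertex. The other side is symmetric. Hence $\gamma$ is the $(a,b)$-term of a cycle of $Y$, and this cycle is a boundary. Subtracting these boundaries from $z$, one for each piece, leaves a cycle of $X$ whose $(a,b)$-term is zero. So $z$ is a boundary, which proves Step 3.

\smallskip
Finally, suppose that $h_{s'}(\B(V,V);\mathbb A)\ne0$ for some $s'\ge s$. Passing repeatedly to a minimal induced subcomplex and then to a vertex link gives some $\B(U,W)$ with $h_s\ne0$, contrary to Step 3. Now apply Lemma~\ref{box}(ii).
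\end{proof}

To get from homology to homotopy we need simple connectivity.

\begin{lemma}\label{simply}
If $\epsilon>0$ is fixed and $p\ge n^{-1/2+\epsilon}$, then $\N[G(n,p)]$ is a.a.\ simply connected.
\end{lemma}

\begin{proof}
If $p\ge n^{-1/4}$, then a.a.\ every three vertices have a common neighbor, and the $2$-skeleton is complete. So assume that $p<n^{-1/4}$, and fix a vertex $o$. A.a.\ every two vertices have a common neighbor other than $o$.

For each $w\ne o$ not adjacent to $o$, consider the bipartite graph between $\Gamma(w)$ and $\Gamma(o)\setminus\Gamma(w)$. A.a.\ both sides have at least $np/2$ vertices, for every $w$. The edges of this graph are independent of its sides. In any cut of it, one of the two parts, say with $i$ vertices, has at least $inp/4$ potential edges to the other. So it is disconnected with probability at most $\sum_{i\ge1}n^ie^{-inp^2/4}=o(1/n)$. Thus a.a.\ all these graphs are connected.

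The closed star of $o$ in $\N[G(n,p)]$ is contractible and contains every vertex. Let $yz$ be an edge of the complex, and let $w\neq o$ be a common neighbor of $y$ and $z$. If $w$ is adjacent to $o$, then $yz$ lies in the star. Otherwise there is a sequence $y=y_0,\dots,y_m=z$ in $\Gamma(w)$ whose consecutive terms have a common neighbor in $\Gamma(o)$. This is a path in the star, and it is homotopic to $yz$ within the simplex $\Gamma(w)$. So every loop can be moved into the star.
\end{proof}

The corollaries now follow. Observe that exchanging the two sides of $\B(V,V)$ pairs off its nonempty faces. Its reduced Euler characteristic is therefore odd. By Lemma~\ref{box}(ii), $\N[G]$ always has some nontrivial homology.

\begin{proof}[Proof of Corollary \ref{dense}]
Here $\ell\to\infty$ and $\ell=O(\log n)$. For $k\le\ell$, the logarithm of the right side in Theorem~\ref{lower} is
\[
O\big((\log\log n)^2+\log\ell\cdot\log(1/p)\big).
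\]
This is $o(\log n)$, and it is $O((\log\log n)^2)$ for fixed $p$. The logarithm of the left side is $(\ell-k-2)\log(1/p)$. So Theorem~\ref{lower}, Lemma~\ref{simply} and the Hurewicz theorem give the lower bounds. Theorem~\ref{upper} applies to the least $k$ with
\[
(k+1-\ell)\log(1/p)\ge(\log n)^{2/3}\log\log n,
\]
which gives the upper bounds. The nontrivial homology must lie in between.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sparse}]
Theorem~\ref{lower} gives $\Ht_k=0$ for $\alpha>-2/(k+2)$, and Theorem~\ref{upper} gives it for $\alpha<-2/(k+1)$. Inside the interval, apply these theorems with $k-1$ and $k+1$ respectively in place of $k$. Only $\Ht_k$ remains, so it is nonzero. Since $\Ht_{k+1}$ vanishes with all coefficients, the universal coefficient theorem shows that $\Ht_k$ is free. If $k\ge3$, then $\alpha>-1/2$ and Lemma~\ref{simply} applies. By the theorems of Hurewicz and Whitehead, the complex is homotopy equivalent to a bouquet of $k$-spheres.
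\end{proof}

\section{Connectivity, index, and clique number}

In the range of Corollary~\ref{dense}, the clique number is a.a.\ $(1+o(1))\ell$, and in the interval of Corollary~\ref{sparse} it is a.a.\ $k+2$; see \cite{Bollo}. So Theorem~\ref{lovasz} recovers the clique number asymptotically in the first case, and exactly in the second when $k\ge3$.

The $\Z_2$-index does no better. The strongest bound in the hierarchy of \cite{MZ} is $\chi(G)\ge\operatorname{ind}(Y)+2$. Here $Y$ is a certain finite free $\Z_2$-complex homotopy equivalent to $\N[G]$, and $\operatorname{ind}(Y)$ is the least $d$ for which there is an equivariant map $Y\to\mathbb S^d$. Suppose that the homology of $Y$ vanishes above dimension $d\ge1$ with all coefficients, and hence so does its cohomology. Let $i$ be largest such that $H^i(Y/\Z_2;\mathbb M)\neq0$ for some $\Z[\Z_2]$-module $\mathbb M$. The surjection $\Z[\Z_2]\otimes\mathbb M\to\mathbb M$ maps $H^i(Y;\mathbb M)$ onto this group, so $i\le d$. All obstructions to an equivariant map $Y\to\mathbb S^d$ therefore vanish. By Theorem~\ref{upper}, the index bound also agrees with the clique number, in the same two senses.

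It remains to explain the conflict with \cite{Kahle}. Let $X_m$ be the graph consisting of a clique $u_1,\dots,u_m$ and vertices $v_1,\dots,v_m$, with $v_j$ adjacent to $u_i$ for $i\ne j$. Theorem 2.7 of \cite{Kahle} asserts that if a maximal clique of order $m$ in $H$ extends to no copy of $X_m$, then $\N[H]$ retracts onto $\mathbb S^{m-2}$. The proof constructs the vertices $v_i$, but does not exclude the possibility that $v_i=u_i$.

\begin{example}\label{counter}
The Gr\"otzsch graph $F$ has vertices $a_i,b_i$ for $i\in\Z_5$, and one more vertex $c$. Its edges are $a_ia_{i+1}$, $b_ia_{i\pm1}$ and $b_ic$. It is the Mycielskian of the $5$-cycle. The Mycielski construction suspends the neighborhood complex up to homotopy \cite{GJS}, so $\N[F]\simeq\mathbb S^2$.

Let $H$ be $F$ with the edge $b_0b_1$ added. Its only triangle is $b_0b_1c$. This is a maximal clique, and $H$ contains no $X_3$. The complex $\N[H]$ is obtained from $\N[F]$ by attaching the tetrahedra $\{a_1,a_4,c,b_1\}$ and $\{a_0,a_2,c,b_0\}$. The first is attached along the triangles $a_1a_4c$ and $a_1a_4b_1$, and the second along $a_0a_2c$ and $a_0a_2b_0$. Both attaching sets are contractible. Hence $\N[H]\simeq\mathbb S^2$, and it does not retract onto a circle.
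\end{example}

Our corollaries show that Corollary 2.8 of \cite{Kahle} is false, as are Corollary 2.9 there for $k\ge2$ and its extension to $\alpha<-1/(k+1)$ in \cite{SY}.

\section{Random clique complexes and bouquets of spheres}

For fixed $k$, Kahle \cite{Sharp} proved that $\Ht_k(X(G(n,p));\mathbb Q)$ has a sharp vanishing threshold at $np^{k+1}=(k/2+1)\log n$. Over the integers, the best earlier bound that we know for $k\ge2$ is Mehta's condition $p\ge n^{-2/(4k-1)+\epsilon}$ \cite{Mehta}. Theorem~\ref{flag} comes within a constant factor of the rational threshold. It yields the following statement, which is Conjecture 5.2 of \cite{Sharp}. Mehta proved the case $k=3$ for $p\ge n^{-2/7+\epsilon}$.

\begin{corollary}
Fix $k\ge3$ and $\epsilon>0$. If $n^{-1/k+\epsilon}\le p\le n^{-1/(k+1)-\epsilon}$, then $X(G(n,p))$ is a.a.\ homotopy equivalent to a bouquet of $k$-spheres.
\end{corollary}

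\begin{proof}
The complex is a.a.\ simply connected when $np^3-3\log n\to\infty$ \cite[Theorem 3.4]{Clique}. So it is a.a.\ $(k-1)$-connected, by Theorem~\ref{flag} and the Hurewicz theorem. For $p\le n^{-1/(k+1)-\epsilon}$ it a.a.\ collapses to a complex of dimension at most $k$ \cite[Theorem 1.1]{Malen}. A $(k-1)$-connected complex of dimension at most $k$ is homotopy equivalent to a bouquet of $k$-spheres.
\end{proof}

For neighborhood complexes we have determined the leading terms only. We do not claim that the logarithmic factors in Theorems~\ref{lower} and~\ref{upper} are optimal, and we have not treated $p$ tending rapidly to $1$. We conjecture that for fixed $p$, both error terms in Corollary~\ref{dense} can be replaced by $O(\log\log n)$.

\end{document}
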